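\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb}
\usepackage[margin=1.1in]{geometry}

\newtheorem{theorem}[equation]{Theorem}
\newtheorem{lemma}[equation]{Lemma}
\newtheorem{proposition}[equation]{Proposition}
\newtheorem{corollary}[equation]{Corollary}
\newtheorem{claim}[equation]{Claim}
\theoremstyle{remark}
\newtheorem{remark}[equation]{Remark}
\numberwithin{equation}{subsection}

\newcommand{\FF}{\mathbb{F}}
\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\EE}{\mathbf{E}}
\newcommand{\bn}{\mathbf{n}}
\newcommand{\bm}{\mathbf{m}}
\newcommand{\be}{\mathbf{e}}
\newcommand{\br}{\mathbf{r}}
\newcommand{\bV}{\mathbf{V}}
\newcommand{\cB}{\mathcal{B}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cI}{\mathcal{I}}
\newcommand{\cM}{\mathcal{M}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\cQ}{\mathcal{Q}}
\newcommand{\cT}{\mathcal{T}}
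\newcommand{\dd}{\mathrm{d}}
\DeclareMathOperator{\ord}{ord}
\DeclareMathOperator{\Fil}{Fil}
\DeclareMathOperator{\Ker}{Ker}
\DeclareMathOperator{\im}{Im}
\DeclareMathOperator{\tr}{tr}

\begin{document}

\title[A vanishing criterion and $v$-adic zeta functions]{A vanishing criterion for Hecke modifications and its application to Newton polygons and $v$-adic zeta functions}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Fix a finite field $\FF_q$ of characteristic $p$, and let $v$ be any finite place of $\FF_q(\theta)$, of degree $d$. We prove that the $p$-adic Newton polygon of a Dirichlet $L$-function modulo $v$ equals its Hodge polygon for all but a proportion $O(d^{-1/(2q+5)})$ of the characters. The main tool is a vanishing criterion for random Hecke modifications of a vector bundle at an arbitrary set of points of the projective line. As an application, we find the exact number of zeros in the closed unit disc for almost every branch of Goss's $v$-adic zeta function.
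\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

\subsection{Motivation}
Stickelberger's theorem expresses the $p$-adic valuation of a Jacobi sum through sums of digits. Up to sign, a Jacobi sum is the only reciprocal root of the $L$-function of a tame character of the projective line with three branch points. With more branch points, the digit sums give only a lower bound for the Newton polygon, and whether this bound is attained depends on the position of the points. The same difficulty arises for $v$-adic zeta functions when the degree of $v$ grows.

Let $q=p^f$, let $A=\FF_q[\theta]$, and let $A_{+,i}$ be the set of monic polynomials of degree $i$. Let $v$ be a finite place of degree $d$, identified with its monic irreducible polynomial, and put $N=q^d-1$. For $s\in\ZZ/N\ZZ\times\ZZ_p$, Goss \cite{Gos79,Gos96} defined the entire function
\[
 \zeta_v(u,s):=\sum_{i\geq0}S_i(s)u^i,\qquad S_i(s):=\sum_{a\in A_{+,i},\ v\nmid a}a^{-s}\in A_v .
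\]
We say that $s$ lies on the \emph{branch} $n$ if its first component is $-n$.

Much is known about the values at $u=1$ and positive integers $s$. They vanish when $q-1$ divides $s$ \cite{Gos79} and are transcendental otherwise \cite{Yu91}. Chen \cite{Che23} proved that the $v$-adic multiple zeta values of Chang and Mishiba form a graded algebra when $d=1$, and Tsui \cite{Tsu26} removed the restriction on $d$.

For the zeros, the degree of $v$ remains an obstacle. The case $d=1$ is settled by \cite{Wan96,She98,DP14}. For general $d$, Kramer-Miller and Upton \cite{KU23} determined the slopes on the branch $n=0$. On the other $q^d-2$ branches, even the length of the first segment of the Newton polygon varies with $v$. To describe what is expected, let $\ell(n)$ be the sum of the base $q$ digits of $n$, and put
\begin{equation}\label{Eq:D}
 D_j(n):=\left\lfloor\frac{\ell(p^jn)}{q-1}\right\rfloor,\qquad D(n):=\min_{0\leq j<f}D_j(n).
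\end{equation}

\begin{theorem}[\cite{Boc13}, see also \cite{She98}]
For $n>0$, the polynomial $\sum_iu^i\sum_{a\in A_{+,i}}a^n\in A[u]$ has degree $D(n)$.
\end{theorem}

Consequently, on a branch $0<n<N$ there are at most $D(n)$ zeros in the closed unit disc, with equality exactly when $v$ does not divide the leading coefficient of this polynomial. Shiomi \cite{Shi13} and B\"ockle and Thakur \cite{BT17} studied this divisibility, which governs the slope zero part of the Jacobian of the $v$-th cyclotomic function field. The latter work finds structural patterns among the exceptions. Our aim is to show that the exceptions are rare at \emph{every} place of large degree, and to do so for all slopes of the Jacobian at once.

\subsection{The main result}
Fix a root $\xi\in\overline{\FF}_p$ of $v$, and let $\omega(a)$ be the Teichm\"uller lift of $a(\xi)$. The nontrivial Dirichlet characters modulo $v$ are the $\omega^n$ with $0<n<N$. Write
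\[
 L(u,\omega^n):=\sum_{i\geq0}\ \sum_{a\in A_{+,i}}\omega^n(a)u^i=\prod_{i=1}^{d-1}(1-\rho_iu),
 \qquad \ord_q\rho_1\leq\cdots\leq\ord_q\rho_{d-1},
\]
where $\ord_q$ is the $p$-adic valuation with $\ord_qq=1$. By the \emph{Hodge polygon} of $\omega^n$ we mean the polygon with slopes
\[
 \mu_i(n):=\frac1f\,\#\{0\leq j<f\mid D_j(n)<i\}\qquad(1\leq i\leq d-1).
\]
This is the $\mu$-ordinary polygon of \cite{Moo04}. The Newton polygon always lies on or above it, by a form of Mazur's inequality \cite{Maz72}. We call $n$ \emph{$\mu$-ordinary at $v$} if $\ord_q\rho_i=\mu_i(n)$ for all $i$.

\begin{theorem}\label{Thm:Main}
There is a constant $C$, depending only on $q$, with the following property. For every finite place $v$ of degree $d$, all but at most
\[
 C\,q^d\,d^{-1/(2q+5)}
\]
of the integers $0<n<q^d-1$ are $\mu$-ordinary at $v$.
\end{theorem}

For $q=p$, this says that almost every character modulo $v$ is ordinary, that is, has only the slopes $0$ and $1$. For $f>1$, the numbers $D_0(n),\dots,D_{f-1}(n)$ are almost always distinct, so almost every character has each of the slopes $0,1/f,\dots,1$ and no others.

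The closest geometric results concern covers with \emph{generic} branch points; see Bouw \cite{Bou01}, Lin, Mantovan and Singal \cite{LMS23}, and Blache \cite{Bla26}. Such results give no information at a prescribed set of points, such as the roots of $v$. Tamagawa \cite{Tam03} does fix the branch points, but he also fixes their number, and his result is about average $p$-ranks.

Theorem~\ref{Thm:Main} answers the question about zeros on almost all branches. It also applies to Thakur's interpolated $v$-adic multiple zeta values \cite[Sec.~5.10]{Tha04}
\[
 Z_v(s_1,\dots,s_m):=\sum_{i_1>\cdots>i_m\geq0}S_{i_1}(s_1)\cdots S_{i_m}(s_m)\in A_v .
\]

\begin{corollary}\label{Cor:Main}
For every finite place $v$ of degree $d$, the following hold for all but at most $Cq^dd^{-1/(2q+5)}$ of the branches $0<n<N$, and for every $s$ on such a branch.
\begin{enumerate}
\item The function $\zeta_v(u,s)$ has exactly $D(n)$ zeros with $|u|_v\leq1$, counted with multiplicity.
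\item The largest depth $m$ for which some $Z_v(s,s_2,\dots,s_m)$ is a $v$-adic unit is $D(n)+1$. It is attained by $Z_v(s,1,\dots,1)$.
\item If $f$ is odd, the central value satisfies
\[
 \ord_qL(q^{-1/2},\omega^n)=\sum_{i=1}^{d-1}\min\{0,\mu_i(n)-\tfrac12\}.
\]
\end{enumerate}
\end{corollary}

\begin{remark}
These are results about valuations. They do not decide whether the single value $\zeta_v(1,s)$ is a unit, and they give no new algebraic independence. We do not expect the exponent $1/(2q+5)$ to be optimal.
\end{remark}

\subsection{Strategy and Organization}
We show that a vertex of the Hodge polygon is attained once a certain vector bundle of rank $q-1$ on $\mathbb{P}^1$ has no sections. Changing one digit of $n$ modifies this bundle at one root of $v$ and at infinity. So we may study the splitting type of a bundle of bounded rank along a random walk on the digits, instead of a Hasse--Witt matrix whose size grows with $d$.

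Two facts then work against each other. A Wronskian estimate forces the sections met along the walk to leave every proper subbundle. On the other hand, sections that span the bundle can all satisfy an unexpected local condition only at the few zeros of their determinant. Hence unexpected sections are rare. Nothing about the roots of $v$ is used here except that they are distinct.

Section 2 collects the facts that we quote and states the vanishing criterion. Section 3 constructs the bundles, verifies the hypothesis of the criterion, and proves Theorem~\ref{Thm:Main} and Corollary~\ref{Cor:Main}. The criterion is proved in the appendix.

We borrow several ideas. Raynaud \cite{Ray82} tested ordinarity with the sheaf of locally exact forms, and Tamagawa \cite{Tam03} used its analogue for iterated Frobenius. The divided exterior powers in Proposition~\ref{Prop:Vertex} are those of Goldring and Nicole \cite{GN17}. The order sequences in Lemma~\ref{Lem:Wronskian} come from St\"ohr and Voloch \cite{SV86}. The appendix uses the standard method of Lyapunov functions for Markov chains.

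\section{Preliminaries}

\subsection{Notation and the setup}\label{Sec:Setup}
\begin{itemize}
\setlength{\leftskip}{0.8cm}
\item[$\FF$] := an algebraic closure of $\FF_p$.
\item[$W$] := the ring of Witt vectors of $\FF$.
\item[$\chi$] := the Euler characteristic of a coherent sheaf.
\item[$\EE$] := expectation. Finite sets carry the uniform measure.
\item[$x_+$] := $\max\{x,0\}$.
\item[$\epsilon$] := $1$ if $q-1$ divides $n$, and $0$ otherwise.
\end{itemize}
If $G$ is a subspace of the generic fibre of a vector bundle $\cF$ on a curve, then $G\cap\cF$ denotes the saturated subbundle with generic fibre $G$.

For $0<n<N$ and $0\leq a<f$, let $\sigma_a$ be the sum of the base $p$ digits of $n$ in the positions congruent to $a$ modulo $f$. Then
\begin{equation}\label{Eq:Digits}
 \ell(p^jn)=\sum_{a=0}^{f-1}p^{(a+j)\bmod f}\sigma_a .
\end{equation}
Thus $D_j(n)$ depends only on $j$ modulo $f$. Multiplication by $p$ modulo $N$ rotates the base $p$ digits, and so it replaces $D_j$ by $D_{j+1}$.

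Let $\lambda$ be a nonzero $v$-torsion point of the Carlitz module. We use the following facts from \cite[Ch.~12]{Ros02}. The extension $\FF_q(\theta,\lambda)/\FF_q(\theta)$ is geometric with Galois group $(A/v)^\times$. It is unramified outside $v$ and $\infty$, and the Frobenius of a monic prime is its residue class. It is totally ramified at $v$ with uniformizer $\lambda$, and the class of $a$ sends $\lambda$ to $a\lambda$ modulo $\lambda^2$.

Let $Y$ be the corresponding smooth projective curve over $\FF$, and let $Y_j$ be the curve with function field $\FF(Y)^{p^j}$. We have equivariant $\FF$-morphisms
\[
 Y=Y_0\to Y_1\to\cdots\to Y_f\cong Y,
\]
whose composite is the $q$-Frobenius. Let $M_j$ be the $\omega^n$-eigenspace of $H^1_{\rm cris}(Y_j/W)$. It is free of rank $h:=d-1-\epsilon$. There are $W$-linear maps $F_j:M_{j+1}\to M_j$ and $V_j=pF_j^{-1}:M_j\to M_{j+1}$, and the trace formula gives (see \cite{KM74})
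\begin{equation}\label{Eq:Trace}
 L(u,\omega^n)=(1-u)^{\epsilon}\det(1-uF_0\cdots F_{f-1}\mid M_0).
\end{equation}

The space $H_j:=M_j/pM_j$ is the $\omega^n$-eigenspace of $H^1_{\rm dR}(Y_j)$. Let $\Fil_j\subset H_j$ be the subspace of regular forms, and put $g_j:=\dim\Fil_j$. On an affine open cover, a de Rham class is represented by forms $\eta^a$ and a cocycle of functions $\tau^{ab}$ with $\eta^a-\eta^b=\dd\tau^{ab}$. By \cite[Sec.~5]{Oda69},
\begin{equation}\label{Eq:Oda}
 F_j(\eta^a,\tau^{ab})=(0,\tau^{ab}),\qquad V_j(\eta^a,\tau^{ab})=(\cC\eta^a,0),\qquad V_j(H_j)=\Fil_{j+1},
\end{equation}
where $\cC$ is the $\FF$-linear Cartier operator from forms on $Y_j$ to forms on $Y_{j+1}$.

\subsection{The vanishing criterion}\label{Sec:Criterion}
Let $\Sigma$ be any set of $d$ points of $\mathbb{A}^1(\FF)$. Let $\cE$ be a vector bundle of rank $r$ on $\mathbb{P}^1_{\FF}$ with generic fibre $E$. Suppose that a complete flag is given in the fibre of $\cE$ at each point of $\Sigma\cup\{\infty\}$.

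For $\bn=(n_x)\in\{0,\dots,r\}^\Sigma$, the \emph{Hecke modification} $\cE(\bn)\subset\cE$ consists of the sections whose value at each $x\in\Sigma$ lies in the member of codimension $n_x$ of the flag. The flag at $\infty$ determines a chain of lattices, infinite in both directions, with steps of length one. Let $\cE(\bn;k)$ be obtained from $\cE(\bn)$ by using at $\infty$ the member of this chain that makes the Euler characteristic equal to $k$. For a subspace $G\subset E$, put
\[
 e(G,\bn):=\chi(G\cap\cE(\bn))-\frac{\dim G}{r}\chi(\cE(\bn)),\qquad \overline e(G):=\EE\,e(G,\bn).
\]
Given a set $\cM$ of proper nonzero subspaces of $E$, we call $\bn$ \emph{$\Delta$-admissible} if $e(G,\bn)\leq-\Delta$ for all $G\in\cM$.

\begin{theorem}\label{Thm:Criterion}
Let $c,C_0>0$. Suppose that $\overline e(G)\leq C_0$ for all $G\in\cM$, and that $\overline e(G)\leq C_0-cd$ for every other proper nonzero subspace $G$ of $E$. Then the proportion of $\bn$ which are $d^{1/4}$-admissible and satisfy $H^0(\cE(\bn;0))\neq0$ is $O(d^{-1/(2r+7)})$. The implied constant depends only on $r$, $c$ and $C_0$.
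\end{theorem}

The hypothesis says that $\cE(\bn)$ is stable on average, by a margin proportional to $d$, apart from the subspaces in $\cM$. The proof is in the appendix.

\section{Main results and their applications}

In this section $\Sigma$ is the set of roots of $v$, and implied constants depend only on $q$.

\subsection{The bundles attached to a word}\label{Sec:Bundles}
For $0\leq j\leq f$, let $X_j$ be the projective line with function field $K_j:=\FF(\theta^{p^j})$. We identify the points of all the $X_j$ and regard all sheaves as $\cO_{X_f}$-modules. Dimensions of generic fibres are taken over $K_f$. The valuation $\ord_x$ is normalized on $K_0$.

Given $\bm=(m_x)\in\ZZ^{\Sigma\cup\{\infty\}}$, let $\cO_j$ be the sheaf of functions in $K_j$ that are regular outside $\Sigma\cup\{\infty\}$ and satisfy $\ord_x\geq m_x$ on that set. Put $\Omega_j:=\cO_j\otimes_{\cO_{X_j}}\Omega^1_{X_j}(\Sigma+\infty)$. Then
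\begin{equation}\label{Eq:Chi}
 \chi(\cO_j)=1-\sum_{x\in\Sigma\cup\{\infty\}}\lceil m_x/p^j\rceil .
\end{equation}
For $j<f$, the sequence
\[
 0\to\cO_{j+1}\to\cO_j\xrightarrow{\ \dd\ }\Omega_j\xrightarrow{\ \cC\ }\Omega_{j+1}\to0
\]
is exact, as one checks on the powers of a local parameter. We put
\[
 B_j:=\cO_j/\cO_{j+1}\cong\Ker(\cC:\Omega_j\to\Omega_{j+1}).
\]
This is a vector bundle of rank $(p-1)p^{f-1-j}$.

A \emph{word} is a sequence $w=(w_0,\dots,w_f)$ of signs with $w_0=w_f=+$. For $0\leq j<f$, put $\cP_j:=\Omega_j$ if $w_{j+1}=+$, and $\cP_j:=\cO_j$ if $w_{j+1}=-$. For a section $y=(y_j)$ of $\bigoplus\cP_j$, put $\eta_j(y):=y_j$ in the first case and $\eta_j(y):=\dd y_j$ in the second, and put $\eta_f(y):=0$. Consider
\[
 \cQ:\qquad\bigoplus_{w_j=-}\cO_j\xrightarrow{\ \alpha\ }\bigoplus_{j=0}^{f-1}\cP_j\xrightarrow{\ \beta\ }\bigoplus_{j\geq1,\ w_j=+}\Omega_j ,
\]
where, with the convention that $\tau_j=0$ when $w_j=+$,
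\[
 \alpha(\tau)_j:=\begin{cases}\dd\tau_j&\text{if }w_{j+1}=+,\\ \tau_j-\tau_{j+1}&\text{if }w_{j+1}=-,\end{cases}
 \qquad\qquad \beta(y)_j:=\cC y_{j-1}-\eta_j(y).
\]
We have $\eta_j(\alpha(\tau))=\dd\tau_j$, and hence $\beta\alpha=0$. Define
\[
 \cB=\cB_w(\bm):=\Ker\beta/\im\alpha .
\]
Its generic fibre $E$ does not depend on $\bm$.

The terms of $\cQ$ fall into blocks $\cQ_0,\dots,\cQ_{f-1}$. The block $\cQ_j$ is $[\Omega_j\to\Omega_{j+1}]$ if $w_{j+1}=+$, and $[\cO_{j+1}\to\cO_j]$ if $w_{j+1}=-$. Its only cohomology is $B_j$, at the term $\cP_j$. For each $1\leq j<f$, there is one further component of the differential. It goes from $\cQ_j$ to $\cQ_{j-1}$ if $w_j=+$, and from $\cQ_{j-1}$ to $\cQ_j$ if $w_j=-$. We draw an arrow $j\to j-1$ or $j-1\to j$ accordingly.

Call $R\subset\{0,\dots,f-1\}$ \emph{closed} if no arrow leaves it. The blocks in a closed set form a subcomplex. The graph has no cycles, so any chain of closed sets can be refined to one that adds a single element at each step. Such a maximal chain filters $\cQ$ with the $\cQ_j$ as quotients. It follows that $\alpha$ is injective and that $\cB$ is a vector bundle of rank $r:=q-1$, filtered with the $B_j$ as quotients. Each closed $R$ gives a subbundle $\cB_R$, with generic fibre $E_R$, and
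\begin{equation}\label{Eq:ChiR}
 \chi(\cB_R)=\sum_{j\in R}\bigl(\chi(\cO_j)-\chi(\cO_{j+1})\bigr).
\end{equation}

Increasing $m_x$ by one replaces $\cB$ by a subsheaf that agrees with it away from $x$. By \eqref{Eq:Chi} and \eqref{Eq:ChiR}, the colength is $1$ if $q\nmid m_x$ and $0$ if $q\mid m_x$. Increasing $m_x$ by $q$ multiplies the lattice at $x$ by a uniformizer of $X_f$. Hence $\cE:=\cB_w(1,\dots,1)$ carries complete flags as in Section~\ref{Sec:Criterion}. If $m_x=n_x+1$ for all $x\in\Sigma$, then $\cB_w(\bm)=\cE(\bn)$ when $m_\infty=1$, and for any $m_\infty$ we have
\begin{equation}\label{Eq:Hecke}
 \cB_w(\bm)=\cE(\bn;k)\qquad\text{with }k=\chi(\cO_0)-\chi(\cO_f).
\end{equation}

\begin{proposition}\label{Prop:Stable}
We have $\overline e(E_R)=O(1)$ for every closed set $R$. Every other subspace $G\subset E$ satisfies $\overline e(G)\leq-d/2q+O(1)$.
\end{proposition}

For the proof, take $m_\infty=1$, and let the $m_x$ with $x\in\Sigma$ be independent and uniform in $\{1,\dots,q\}$. If $\cF$ is one of the bundles above and $G$ is a subspace of its generic fibre, put
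\[
 \widetilde e(G):=\EE\,\chi(G\cap\cF)+\frac d2\dim G .
\]
By \eqref{Eq:Chi}, we have $\widetilde e(K_j)=-d/2+O(1)$ for $\cF=\cO_j$. So $\widetilde e$ is $O(1)$ on the generic fibre of each $B_j$ and each $\cB_R$. In particular $\overline e=\widetilde e+O(1)$ on subspaces of $E$, which gives the first assertion. The second needs two lemmas.

\begin{lemma}\label{Lem:Digits}
Let $Q$ be a power of $p$. Let $\cI\subset\{0,\dots,Q-1\}$ be a set of $k\geq1$ integers that is stable under lowering a base $p$ digit. Then $\sum_{i\in\cI}i\leq Q(k-1)/2$, and the inequality is strict unless $k$ is a power of $p$.
\end{lemma}

\begin{proof}
We use induction on $Q$, the case $Q=1$ being clear. Sort $\cI$ by the last digit, writing $\cI=\bigcup_{a=0}^{s-1}(a+p\cI_a)$ with $s\leq p$. The sets $\cI_a$ have the same stability property, and their sizes satisfy $Q/p\geq k_0\geq\cdots\geq k_{s-1}\geq1$. Hence
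\[
 \sum_{i\in\cI}i\leq\sum_{a=0}^{s-1}\Bigl(ak_a+\frac{Q(k_a-1)}2\Bigr)\leq\frac Qp\cdot\frac{s(s-1)}2+\frac{Q(k-s)}2\leq\frac{Q(k-1)}2 .
\]
Suppose that equality holds throughout. If $s=1$, then $k=k_0$ is a power of $p$ by induction. If $s>1$, then $s=p$ and every $k_a$ equals $Q/p$, so $k=Q$.
\end{proof}

\begin{lemma}[cf.~\cite{SV86}]\label{Lem:Wronskian}
Put $Q=q/p^j$. Let $G$ be a subspace of dimension $0<k<Q$ of the generic fibre of $\cF$.
\begin{enumerate}
\item If $\cF=\cO_j$ and $k$ is not a power of $p$, then $\widetilde e(G)\leq-d/2-d/2q+O(1)$.
\item If $\cF=\Omega_j$ and $Q-k$ is not a power of $p$, then $\widetilde e(G)\leq-d/2q+O(1)$.
\end{enumerate}
\end{lemma}

\begin{proof}
Let $z=\theta^{p^j}$. In case (2), divide forms by $\dd z$, so that $G\subset K_j$ in both cases. Up to a bounded change at $\infty$, the sheaf $\cF$ is obtained from $\cO_{X_j}$ by prescribing an order of vanishing on $X_j$ at each $x\in\Sigma$. This order is uniform in $\{1,\dots,Q\}$ in case (1), and in $\{0,\dots,Q-1\}$ in case (2).

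Write $G\cap\cO_{X_j}\cong\bigoplus_{a=1}^k\cO_{X_f}(-\delta_a)$ and put $\delta=\sum\delta_a$. This gives a basis of the bundle over $\mathbb{A}^1$ consisting of polynomials $P_a\in\FF[z]$ of degree at most $Q\delta_a$. The bundle is saturated, so the $P_a$ are linearly independent over $\FF$ modulo $(z-z(x))^Q$. Their $\FF$-span therefore has vanishing orders $o_1(x)<\cdots<o_k(x)<Q$ at $x$. Prescribing the order $o\leq Q$ at $x$ lowers the Euler characteristic by $\#\{a\mid o_a(x)<o\}$. In case (1) we obtain
\begin{equation}\label{Eq:Mean}
 \widetilde e(G)=-\delta-\frac{dk}2+\frac1Q\sum_{x\in\Sigma}\sum_ao_a(x)+O(1).
\end{equation}
In case (2), the same formula holds with $dk/Q$ added.

The Hasse derivatives $\partial^{(i)}$ with $i<Q$ span $\mathrm{End}_{K_f}(K_j)$ over $K_j$. So the vectors $(\partial^{(i)}P_a)_a$ with $i<Q$ span $K_j^k$. Let $\cI$ be the set of the $k$ indices $i$ whose vector is not in the span of the earlier ones, and put $\sigma=\sum_{i\in\cI}i$. Suppose that $i\notin\cI$ and $p\nmid\binom{i'}{i}$. Applying $\partial^{(i'-i)}$ to the relation for $i$ shows that $i'\notin\cI$. By Lucas's theorem, $\cI$ is stable under lowering a digit.

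The Wronskian $\det(\partial^{(i)}P_a)_{i\in\cI,\,a}$ is a nonzero polynomial of degree at most $Q\delta$. Its order at $x$ is at least $\sum_ao_a(x)-\sigma$. Hence the double sum in \eqref{Eq:Mean} is at most $Q\delta+d\sigma$. This gives, in the two cases respectively,
\[
 \widetilde e(G)\leq\frac dQ\Bigl(\sigma-\frac{Qk}2\Bigr)+O(1),\qquad
 \widetilde e(G)\leq\frac dQ\Bigl(\sigma-\frac{(Q-2)k}2\Bigr)+O(1).
\]
In case (1), Lemma~\ref{Lem:Digits} gives $2\sigma\leq Q(k-1)-1$. In case (2), apply that lemma to $\{Q-1-i\mid 0\leq i<Q,\ i\notin\cI\}$. This set has $Q-k$ elements and sum $\sigma+(Q-1)(Q-2k)/2$, so $2\sigma\leq(Q-2)k-1$. Since $Q\leq q$, both assertions follow.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{Prop:Stable}]
A subspace $G\subset E$ induces a subspace in each quotient of a filtration of $\cB$ by subbundles. Saturation can only increase Euler characteristics, so $\widetilde e(G)$ is at most the sum of the values of $\widetilde e$ on these induced subspaces.

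Take the filtration given by a maximal chain of closed sets. Suppose that the subspace induced in some $B_j$ is proper and nonzero. Its inverse image in $K_j$ has dimension strictly between two consecutive powers of $p$. By Lemma~\ref{Lem:Wronskian}(1), after subtracting $\widetilde e(K_{j+1})$, it contributes at most $-d/2q+O(1)$. Zero and full subspaces contribute $O(1)$, so the desired bound holds.

We may therefore assume that, for every maximal chain, each induced subspace is zero or full. Let $R$ be the set of $j$ for which it is full. Since $\dim G=(p-1)\sum_{j\in R}p^{f-1-j}$, the set $R$ does not depend on the chain. If $R$ is closed, a chain passing through $R$ shows that $G=E_R$.

Otherwise, some arrow joining $j$ and $j+1$ has its tail in $R$ and its head outside $R$. The vertices other than $j$ and $j+1$ that can be reached from the tail form a closed set. It remains closed when we add the head and then the tail. So there is a maximal chain in which the head and the tail are added consecutively. Merge these two steps into one quotient $\cF$, and put $Q=q/p^j$.

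If $w_{j+1}=-$, then $\cF=(\cO_j\oplus B_{j+1})/\cO_{j+1}\cong\cO_j/\cO_{j+2}$, and the tail is $j$. The induced subspace has dimension $Q-Q/p$, so its inverse image in $K_j$ has dimension $(p^2-p+1)Q/p^2$.

If $w_{j+1}=+$, then $\cF\cong\cC^{-1}(B_{j+1})=\Ker(\cC^2:\Omega_j\to\Omega_{j+2})$, which is saturated in $\Omega_j$, and the tail is $j+1$. The induced subspace has dimension $Q/p-Q/p^2$, so its codimension in the generic fibre of $\Omega_j$ is $(p^2-p+1)Q/p^2$.

This number is not a power of $p$. In both cases Lemma~\ref{Lem:Wronskian} shows that $\cF$ contributes at most $-d/2q+O(1)$, and the remaining quotients contribute $O(1)$.
\end{proof}

\subsection{Newton polygons}
Fix $0<n<N$. Choose a nonzero $\omega^n$-eigenfunction $\varphi\in\FF(Y_f)$. The corresponding eigenspace of $\FF(Y_j)$ is $K_j\varphi$. Since $\varphi^N\in K_f$, the orders $\ord_x\varphi\in\mathbb{Q}$ are well defined. After multiplying $\varphi$ by an element of $K_f$, we may assume that they are zero outside $\Sigma\cup\{\infty\}$ and lie in $(-q,0]$ on $\Sigma$. From now on we take
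\[
 m_x:=\lceil-\ord_x\varphi\rceil\qquad(x\in\Sigma\cup\{\infty\}).
\]
Then $\varphi\cO_j$ is the sheaf of regular $\omega^n$-eigenfunctions on $Y_j$. As the cover is tame, $\varphi\Omega_j$ contains the regular $\omega^n$-eigenforms. Multiplication by $\varphi$ commutes with $\dd$ and $\cC$ on $Y_j$ for $j<f$.

\begin{lemma}\label{Lem:Eigen}
Write $N-n=\sum_{i=0}^{d-1}c_iq^i$ in base $q$. Then $m_x=c_i+1$ at $x=\xi^{q^i}$. Moreover,
\[
 g_j=h+\chi(\cO_j)=d-1-D_{f-j}(n)\qquad(0\leq j\leq f).
\]
\end{lemma}

\begin{proof}
At $x=\xi^{q^i}$ we have $\ord_x\lambda=1/N$, and $a$ multiplies the leading term of $\lambda$ by $a(\xi)^{q^i}$. So the integer $N\ord_x\varphi$ is congruent to $q^{-i}n$ modulo $N$. It is also divisible by $q$. Writing $\{\cdot\}$ for the fractional part, we get
\[
 -\ord_x\varphi=q\,\{q^{d-1-i}(N-n)/N\}.
\]
This is not an integer, and its integer part is $c_i$. The first assertion follows.

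The character is nontrivial, so $H^0(\cO_j)=0$. The Hodge exact sequence then gives $h-g_j=\dim H^1(\cO_j)=-\chi(\cO_j)$. The orders of $\varphi$ sum to zero, so by \eqref{Eq:Chi},
\[
 1-\chi(\cO_j)=\sum_{x\in\Sigma\cup\{\infty\}}\{p^{-j}\ord_x\varphi\}.
\]
The terms with $x\in\Sigma$ add up to $\sum_i\{q^ip^{f-j}n/N\}=\ell(p^{f-j}n)/(q-1)$. The term at $\infty$ rounds this up to an integer. Hence $-\chi(\cO_j)=D_{f-j}(n)-\epsilon$.
\end{proof}

Put $\bV:=V_{f-1}\cdots V_0$, an endomorphism of $M_0$. Let $w(n)$ be the word with $w_j=+$ exactly when $g_j\geq g_0$, and put $\cB(n):=\cB_{w(n)}(\bm)$.

\begin{proposition}\label{Prop:Vertex}
For $0\leq k\leq h$ we have
\[
 \ord_p\tr(\wedge^k\bV)\geq\sum_{j=1}^f(k-g_j)_+ .
\]
Equality holds for $k=0$ and $k=h$. If $H^0(\cB(n))=0$, it also holds for $k=g_0$.
\end{proposition}

\begin{proof}
By \eqref{Eq:Oda}, there are bases of $M_j$ and $M_{j+1}$ in which $V_j$ is diagonal, with $g_{j+1}$ entries equal to $1$ and the others equal to $p$. Hence $\wedge^kV_j$ is divisible by $p^{(k-g_{j+1})_+}$. This proves the inequality, and the equality for $k=0,h$.

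Now let $k=g_0=g_f$, and assume that $H^0(\cB(n))=0$. Let $T_j:\wedge^kH_j\to\wedge^kH_{j+1}$ be the reduction of $p^{-(k-g_{j+1})_+}\wedge^kV_j$. The image of $T:=T_{f-1}\cdots T_0$ lies in the line $\wedge^k\Fil_f=\wedge^k\Fil_0$. So it suffices to show that $T$ is nonzero on this line. For a subspace $U\subset H_j$ of dimension $k$, the diagonal form of $V_j$ shows the following.
\begin{itemize}
\item If $w_{j+1}=+$ and $V_j$ is injective on $U$, then $T_j(\wedge^kU)=\wedge^kV_j(U)$.
\item If $w_{j+1}=-$ and $U+\im F_j=H_j$, then $F_j^{-1}(U)$ has dimension $k$, and $T_j(\wedge^kU)=\wedge^kF_j^{-1}(U)$.
\end{itemize}

Let $Z_j$ be the space of chains $(\gamma_0,\dots,\gamma_j)\in\Fil_0\times H_1\times\cdots\times H_j$ such that
\[
 \gamma_{i+1}=V_i\gamma_i\ \text{ if }w_{i+1}=+,\qquad \gamma_i=F_i\gamma_{i+1}\ \text{ if }w_{i+1}=-.
\]
We claim that a chain in $Z_f$ with $\gamma_f=0$ is zero. Take an affine open cover of $\mathbb{P}^1$, and represent $\gamma_j$ by a cocycle $(\varphi\eta_j^a,\varphi\tau_j^{ab})$. If $w_j=+$, then $\gamma_j\in\Fil_j$, and we take $\tau_j^{ab}=0$. In particular $\eta_f^a=0$. We now use \eqref{Eq:Oda}. If $w_{j+1}=+$, then $\cC\eta_j^a=\eta_{j+1}^a$, and we put $y_j^a:=\eta_j^a$. If $w_{j+1}=-$, there are sections $y_j^a$ of $\cO_j$ with
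\[
 \eta_j^a=\dd y_j^a,\qquad \tau_j^{ab}-\tau_{j+1}^{ab}=y_j^a-y_j^b .
\]
Thus $\eta_j(y^a)=\eta_j^a$, $\beta(y^a)=0$ and $y^a-y^b=\alpha(\tau^{ab})$. So the $y^a$ define a global section of $\cB(n)$, which must vanish. Since $\alpha$ is injective, we have $y^a=\alpha(\tau^a)$ for unique sections $\tau^a$, and $\tau^{ab}=\tau^a-\tau^b$. Also $\eta_j^a=\dd\tau_j^a$. Every $\gamma_j$ is therefore zero, as claimed.

By the claim, $\dim Z_f\leq\dim\Fil_f=k=\dim Z_0$. If $w_{j+1}=+$, then $\dim Z_{j+1}=\dim Z_j$. If $w_{j+1}=-$, then $\dim Z_{j+1}-\dim Z_j$ is the codimension of $U_j+\im F_j$ in $H_j$, where $U_j$ is the image of $Z_j$ in $H_j$. Hence all these codimensions vanish, and every $Z_j$ has dimension $k$. A chain ending in $0$ can be extended by zeros, so the claim also gives $Z_j\cong U_j$.

Thus each $U_j$ has dimension $k$, and $U_{j+1}$ is $V_j(U_j)$ or $F_j^{-1}(U_j)$ according to the sign $w_{j+1}$. The two rules above give $T_j(\wedge^kU_j)=\wedge^kU_{j+1}$ for every $j$. Hence $T$ is nonzero on $\wedge^k\Fil_0$.
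\end{proof}

\begin{proof}[Proof of Theorem~\ref{Thm:Main}]
We may assume that $d$ is large. Call $n$ \emph{separated} if $|D_i(n)-D_j(n)|\geq2d^{1/4}$ whenever $i\not\equiv j\pmod f$. By \eqref{Eq:Digits}, the difference $\ell(p^in)-\ell(p^jn)$ is a linear form in the $\sigma_a$ in which $\sigma_0$ has a nonzero coefficient. For $n$ uniform in $[0,N]$, the $\sigma_a$ are independent. Moreover $\sigma_0$ is a sum of $d$ independent uniform digits, so it takes each value with probability $O(d^{-1/2})$. Hence all but a proportion $O(d^{-1/4})$ of the $n$ are separated.

Let $n$ be separated, and put $\bn=(m_x-1)_{x\in\Sigma}$. By Lemma~\ref{Lem:Eigen}, this is the vector of digits of $N-n$, so it determines $n$. By the same lemma and \eqref{Eq:Hecke}, we have $\cB(n)=\cE(\bn;0)$, where $\cE$ is the bundle attached to $w(n)$. Let $\cM$ consist of the $E_R$ with $R$ closed, nonempty and proper.

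Such a set $R$ is a union of maximal intervals $\{a,\dots,b-1\}$. Closedness means that $w_b=+$, and that either $a=0$ or $w_a=-$. Hence $g_a\leq g_0\leq g_b$. Also $a\not\equiv b\pmod f$, because $R$ is proper. By \eqref{Eq:ChiR} and Lemma~\ref{Lem:Eigen},
\[
 \chi(\cB_R)=\sum(g_a-g_b)\leq-2d^{1/4},
\]
where the sum is over the intervals. The quantity $\chi(\cB_R)-\frac1r\dim E_R\cdot\chi(\cB)$ is periodic in $m_\infty$ with period $q$, and it changes by at most $1$ at each step. Therefore $e(E_R,\bn)=\chi(\cB_R)+O(1)$, and $\bn$ is $d^{1/4}$-admissible.

By Proposition~\ref{Prop:Stable}, we may apply Theorem~\ref{Thm:Criterion} with $r=q-1$ to each of the $2^{f-1}$ words. We conclude that $H^0(\cB(n))=0$ for all but $O(q^dd^{-1/(2q+5)})$ values of $n$. After enlarging the exceptional set by a factor of at most $f$, we may assume this vanishing for the residues of $n,pn,\dots,p^{f-1}n$ modulo $N$.

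The $L$-functions of these $f$ characters are conjugate under the Frobenius of $W$, so they have the same Newton polygon. They also have the same multiset $\{g_1,\dots,g_f\}$, and each member of it is the number $g_0$ of one of them. By \eqref{Eq:Trace} and Proposition~\ref{Prop:Vertex}, the Newton polygon of $\det(1-u\bV)$ passes through every vertex of the convex function $k\mapsto\sum_j(k-g_j)_+$, and lies on or above it. So the two coincide, and the eigenvalues of $\bV$ have $p$-adic valuations $\#\{j\mid g_j<k\}$ for $1\leq k\leq h$.

Finally, $F_0\cdots F_{f-1}=q\bV^{-1}$. The $i$-th smallest $p$-adic valuation of its eigenvalues is
\[
 \#\{j\mid h-g_j<i\}=\#\{j\mid D_j(n)<i+\epsilon\}=f\mu_{i+\epsilon}(n).
\]
When $\epsilon=1$, the factor $1-u$ in \eqref{Eq:Trace} supplies the slope $\mu_1(n)=0$. Hence $n$ is $\mu$-ordinary at $v$.
\end{proof}

\subsection{Zeta functions and multiple zeta values}

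\begin{proof}[Proof of Corollary~\ref{Cor:Main}]
Let $n$ be $\mu$-ordinary at $v$, and let $s$ lie on the branch $n$. Under $A/v\cong\FF_q(\xi)$, the reduction of $\zeta_v(u,s)$ modulo $v$ equals the reduction of $L(u,\omega^n)$ modulo $p$. Its degree is the number of slopes equal to zero, namely $D:=D(n)$. Thus $S_D(s)$ is a unit, and $v$ divides $S_i(s)$ for all $i>D$. Assertion (1) follows from the Weierstrass preparation theorem.

Every term of $Z_v(s,s_2,\dots,s_m)$ has $i_1\geq m-1$, so $v$ divides this value when $m>D+1$. When $m=D+1$, only one term survives modulo $v$, and
\[
 Z_v(s,1,\dots,1)\equiv S_D(s)\prod_{i=0}^{D-1}S_i(1)\pmod v .
\]
For $i<d$, Carlitz's formula $S_i(1)=\prod_{j=1}^i(\theta-\theta^{q^j})^{-1}$ (see \cite[Ch.~5]{Tha04}) shows that $S_i(1)$ is a unit. Since $D<d$, this proves (2).

If $f$ is odd, no $\mu_i(n)$ equals $1/2$. Hence $\ord_q(1-\rho_iq^{-1/2})=\min\{0,\mu_i(n)-\frac12\}$ for each $i$, which proves (3).
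\end{proof}

\appendix
\section{}

\subsection{Some Lemmas}
We keep the notation and hypotheses of Theorem~\ref{Thm:Criterion}. Implied constants depend only on $r$, $c$ and $C_0$. We may assume that $d$ is large. After halving $c$, we then have $\overline e(G)\leq-cd$ for every proper nonzero $G\notin\cM$.

Consider the Markov chain on $\{0,\dots,r\}^\Sigma$ whose step $\bn\mapsto\bn'$ picks a coordinate uniformly and gives it a new uniform value. The uniform measure is stationary. For fixed $G$, the function $e(G,\bn)$ is a sum of functions of single coordinates. Hence
\begin{equation}\label{Eq:Drift}
 \EE\bigl[e(G,\bn')-e(G,\bn)\mid\bn\bigr]=\frac{\overline e(G)-e(G,\bn)}d,\qquad |e(G,\bn')-e(G,\bn)|\leq r .
\end{equation}

Let $G\subset E$ have dimension $s\geq1$. Write $G\cap\cE(\bn)\cong\bigoplus_{i=1}^s\cO(a_i)$ with $a_1\geq\cdots\geq a_s$, and put
\[
 b_i=b_i(G,\bn):=a_i+1-\chi(\cE(\bn))/r .
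\]
Let $J$ consist of $s$ and of the indices $i<s$ with $b_i-b_{i+1}>2$. For $i\in J$, let $G_i$ be the generic fibre of the sum of the first $i$ summands. Then $e(G_i,\bn)=b_1+\cdots+b_i$.

\begin{lemma}\label{Lem:Drift}
Let $\Phi:\mathbb{R}\to\mathbb{R}$ have a $2$-Lipschitz derivative, and put $\Xi(\bn):=\sum_i\Phi(b_i(G,\bn))$. Put $\delta_i:=\Phi'(b_i)-\Phi'(b_{i+1})$ for $i<s$, and $\delta_s:=\Phi'(b_s)$. Then
\[
 \EE\bigl[\Xi(\bn')-\Xi(\bn)\mid\bn\bigr]=\sum_{i\in J}\delta_i\,\frac{\overline e(G_i)-e(G_i,\bn)}d+O(1).
\]
\end{lemma}

\begin{proof}
Let $x$ be the chosen coordinate. One of $\cE(\bn)$ and $\cE(\bn')$ lies between the other and its twist by $-x$. The same holds for the induced subbundles and quotients. So each $a_i$ changes by at most $1$, as does $\chi(\cE(\bn))/r$, and in the same direction. Hence $|b_i'-b_i|\leq1$, where $b_i'=b_i(G,\bn')$. Taylor's formula and summation by parts give
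\[
 \Xi(\bn')-\Xi(\bn)=\sum_{i=1}^s\delta_i\sum_{l\leq i}(b_l'-b_l)+O(1).
\]
The terms with $i\notin J$ are $O(1)$, since there $|\delta_i|\leq4$. Let $i\in J$ with $i<s$. The summands of $G_i\cap\cE(\bn')$ have degree at least $a_i-1$. Those of the quotient of $G\cap\cE(\bn')$ by it have degree at most $a_{i+1}+1<a_i-1$. So $G_i$ is still spanned by the first $i$ summands. For every $i\in J$, the inner sum is therefore $e(G_i,\bn')-e(G_i,\bn)$. Now apply \eqref{Eq:Drift}.
\end{proof}

Put $\Lambda:=\lceil d^{1/(2r+7)}\rceil$ and $T:=\Lambda^2$. Note that $T=o(d^{1/4})$. Call $\bn$ \emph{good} if it is $\frac12d^{1/4}$-admissible and $b_1(E,\bn)\leq\Lambda$.

\begin{lemma}\label{Lem:Good}
The proportion of $\bn$ which are $\frac12d^{1/4}$-admissible but not good is $O(1/\Lambda)$.
\end{lemma}

\begin{proof}
Apply Lemma~\ref{Lem:Drift} with $G=E$ and $\Phi(b)=b^2$. The term $i=r$ vanishes. For $i\in J$ with $i<r$, we have $\delta_i=2(b_i-b_{i+1})$. Since the $b_l$ sum to zero,
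\[
 e(G_i,\bn)\geq\frac{i(r-i)}r(b_i-b_{i+1})\geq\frac{\delta_i}4>0 .
\]
If $G_i\in\cM$, the $i$-th term is at most $\delta_i(C_0-\delta_i/4)/d\leq C_0^2$. Otherwise it is at most $-c\delta_i$. The first case cannot occur for admissible $\bn$, and $0\leq b_1\leq\sum_{i<r}(b_i-b_{i+1})$. So the expected change of $\Xi$ is at most $O(1)-cb_1(E,\bn)$ for admissible $\bn$, and at most $O(1)$ for all $\bn$.

By stationarity, the average of this expected change is zero. Hence the function equal to $b_1(E,\bn)$ on admissible $\bn$, and to $0$ elsewhere, has mean $O(1)$. Markov's inequality completes the proof.
\end{proof}

\begin{lemma}\label{Lem:Escape}
Start the chain $\bn_0,\bn_1,\dots$ at a good state, and fix a proper nonzero subspace $G\subset E$. The expected number of times $0\leq t<T$ with $G\cap H^0(\cE(\bn_t;1))\neq0$ is $O(\Lambda)$.
\end{lemma}

\begin{proof}
By \eqref{Eq:Drift}, every $\bn_t$ with $t<T$ is $r\Lambda$-admissible. Apply Lemma~\ref{Lem:Drift} at $\bn_t$ with $\Phi(b)=((b+\Lambda)_+)^2$. All the $\delta_i$ are nonnegative. If $i\in J$ and $\delta_i>0$, then $b_i>-\Lambda$, so $e(G_i,\bn_t)>-r\Lambda$. Hence $G_i\notin\cM$, and
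\[
 \frac{\overline e(G_i)-e(G_i,\bn_t)}d\leq-c+\frac{r\Lambda}d\leq-\frac c2 .
\]
Since $\sum_{i\in J}\delta_i=\Phi'(b_1)+O(1)$, the expected change of $\Xi$ is at most $O(1)-c\,(b_1(G,\bn_t)+\Lambda)_+$. We have $\Xi\geq0$, and $\Xi(\bn_0)\leq4r\Lambda^2$ because $b_1(G,\bn_0)\leq b_1(E,\bn_0)\leq\Lambda$. Summing over $t$ gives
\[
 \sum_{t<T}\EE\,(b_1(G,\bn_t)+\Lambda)_+=O(\Lambda^2).
\]

It remains to see that $b_1(G,\bn)\geq0$ whenever $G$ contains a nonzero section of $\cE(\bn;1)$. Choose $l$ with $1\leq\chi(\cE(\bn))+rl\leq r$. Then $\cE(\bn;1)\subset\cE(\bn)(l\infty)$, so $a_1\geq-l$. Hence $b_1\geq1-l-\chi(\cE(\bn))/r\geq0$.
\end{proof}

\subsection{Proof of Theorem~\ref{Thm:Criterion}}
Let $\be_x$ be the unit vector at $x\in\Sigma$, and fix $k\in\{0,1\}$. If $n_x<r$, then $\cE(\bn+\be_x;k-1)$ is a subsheaf of $\cE(\bn;k)$, with quotient of length one supported at $x$. Call the pair $(\bn,x)$ \emph{$k$-degenerate} if $n_x<r$ and
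\[
 H^0(\cE(\bn+\be_x;k-1))=H^0(\cE(\bn;k))\neq0 .
\]

Run the chain from a uniform state, and choose $x\in\Sigma$ uniformly and independently. Let $\cT$ be the set of times $0\leq t<T$ at which $\bn_t$ is good and $(\bn_t,x)$ is $k$-degenerate. Let $G(t)\subset E$ be the subspace spanned by the $H^0(\cE(\bn_{t'};k))$ with $t'\in\cT$ and $t'\leq t$. The argument consists of three claims.

\begin{claim}\label{Claim:Span}
The probability that $G(T-1)=E$ is $O(T^{r+1}/d)$.
\end{claim}

\begin{proof}
Fix the trajectory of the chain. The bundle $\cF:=\sum_{t<T}\cE(\bn_t;k)$ has degree $O(T)$, since each step changes one lattice on $\Sigma$, and the lattice at $\infty$, by length at most $r$. Consider the tuples of times $(t_1,\dots,t_r)$, repetitions allowed, for which $E$ has a basis $s_1,\dots,s_r$ with $s_i\in H^0(\cE(\bn_{t_i};k))$. Fix one such basis for each tuple. Then $s_1\wedge\cdots\wedge s_r$ is a nonzero section of $\det\cF$, so it has $O(T)$ zeros.

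Suppose that $G(T-1)=E$ and that the chain never picked the coordinate $x$. Then one of these tuples lies in $\cT^r$. All the $\cE(\bn_t;k)$ agree with $\cF$ near $x$, and degeneracy puts all the $s_i(x)$ in the same hyperplane of the fibre. So $x$ is a zero of $s_1\wedge\cdots\wedge s_r$. In total, at most $T+O(T^{r+1})$ points $x$ are possible.
\end{proof}

\begin{claim}\label{Claim:Degenerate}
The proportion of pairs $(\bn,x)$ such that $\bn$ is $\frac12d^{1/4}$-admissible and $(\bn,x)$ is $k$-degenerate is $O(1/\Lambda)$.
\end{claim}

\begin{proof}
By Lemma~\ref{Lem:Good}, it suffices to bound the proportion $\pi$ of pairs that are $k$-degenerate with $\bn$ good. By stationarity, $\EE\,\#\cT=\pi T$.

Fix $x$ and $0<i<r$. Let $t_i$ be the first time, if there is one, at which $\dim G(t)=i$. This is a stopping time, and $G(t_i)$ is determined by the trajectory up to $t_i$. The state $\bn_{t_i}$ is good because $t_i\in\cT$. Every $t\in\cT$ with $\dim G(t)=i$ satisfies
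\[
 0\neq H^0(\cE(\bn_t;k))\subset G(t_i)\cap H^0(\cE(\bn_t;1)).
\]
By the strong Markov property and Lemma~\ref{Lem:Escape}, the expected number of such $t$ is $O(\Lambda)$. The times with $G(t)=E$ are controlled by Claim~\ref{Claim:Span}. Hence
\[
 \pi T=O(\Lambda)+O(T^{r+2}/d),
\]
and so $\pi=O(1/\Lambda+\Lambda^{2r+2}/d)=O(1/\Lambda)$.
\end{proof}

\begin{claim}
The proportion of $d^{1/4}$-admissible $\bn$ with $H^0(\cE(\bn;0))\neq0$, among all $\bn$, is $O(1/\Lambda)$.
\end{claim}

\begin{proof}
Let $\br=(r,\dots,r)$, and let $\cE^*$ be the Serre dual of $\cE(\br)$, with the flags given by the dual chains of lattices. Then $\cE^*(\br-\bn;-k)$ is the Serre dual of $\cE(\bn;k)$. Comparing degrees gives $e(G^\perp,\br-\bn)=e(G,\bn)$. So $\cE^*$ satisfies the hypotheses of Theorem~\ref{Thm:Criterion} with the set $\{G^\perp\mid G\in\cM\}$, and Claim~\ref{Claim:Degenerate} applies to it as well.

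Let $\bn$ be $d^{1/4}$-admissible with $H^0(\cE(\bn;0))\neq0$. Then also $H^1(\cE(\bn;0))\neq0$. Let $x$ be any point with $n_x>0$. The inclusion
\[
 \cE(\bn;0)\subset\cE(\bn-\be_x;1)
\]
has colength one, so it induces an isomorphism on $H^0$ or on $H^1$. In the first case, $(\bn-\be_x,x)$ is $1$-degenerate for $\cE$. In the second case, Serre duality shows that $(\br-\bn,x)$ is $0$-degenerate for $\cE^*$. In both cases the state is $\frac12d^{1/4}$-admissible, and the new pair determines $(\bn,x)$.

By Claim~\ref{Claim:Degenerate}, the pairs $(\bn,x)$ under consideration form a proportion $O(1/\Lambda)$ of all pairs. By Chebyshev's inequality, all but a proportion $O(1/d)$ of the vectors $\bn$ have at least $d/3$ nonzero coordinates. This proves the claim, and with it Theorem~\ref{Thm:Criterion}.
\end{proof}

\end{document}
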